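\documentclass[12pt,a4paper]{article}
\usepackage{amssymb,amsthm,amsmath}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{\textbf{Remark}}

\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\HH}{\mathfrak{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\ov}[1]{\overline{#1}}

\begin{document}

\title{\textbf{Local-global principle for twisted flag varieties over fraction fields of two-dimensional henselian domains}}
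\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $L$ be the fraction field of a 2-dimensional normal excellent henselian local domain with perfect residue field. We show that a twisted flag variety of a connected reductive $L$-group has a rational point as soon as it has a point over the completion of $L$ at every divisorial valuation. Neither the type of the group nor the residue characteristic is restricted. The same principle follows for function fields of curves over complete discretely valued fields with perfect residue field. For tamely ramified groups over $L$, the residue field may be arbitrary.
\end{abstract}

\section{Statements of results}

Throughout the paper, $R$ is a 2-dimensional normal excellent henselian local domain with fraction field $L$ and residue field $k$. As in \cite{Hu}, $\Omega_R$ is the set of discrete valuations of $L$ attached to prime divisors on regular proper models of $\Spec R$. It consists of the valuations given by the height 1 primes of $R$, and of those which dominate $R$ and whose residue field is transcendental over $k$ (cf.\ \cite[Lemmas 2.1 and 3.1]{Hu}).

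Suppose first that $2$ is invertible in $R$. Extending work of Colliot-Th\'el\`ene, Ojanguren and Parimala \cite{CTOP}, Hu \cite{Hu} established the local-global principle with respect to $\Omega_R$ for the isotropy of quadratic forms of rank 3 or 4. He obtained it in rank $\ge5$ when $R$ is a power series ring over a complete discrete valuation ring and $k$ satisfies a condition which holds for $C_1$ fields. Harbater, Hartmann and Krashen \cite[Coro.~4.7]{HHK15} treated all ranks $\ge3$, with respect to all discrete valuations, for $R$ complete and either regular or equicharacteristic. Becher, Grimm and Gupta \cite{BGG} have recently reduced the set of valuations needed.

A smooth quadric of positive dimension is an example of a \emph{twisted flag variety}, i.e., of the variety of parabolic subgroups of a given type in a connected reductive group. Over function fields of $p$-adic curves, the local-global principle for all such varieties was conjectured by Colliot-Th\'el\`ene, Parimala and Suresh \cite{CTPS}. Classical groups were studied in \cite{CTPS,RS,Wu,PS,Me}. Gille and Parimala \cite{GP} proved the principle for curves over any complete discretely valued field, provided that the residue characteristic does not divide the order of the automorphism group of the root system. Without this proviso, their general result uses all valuations of rank 1.

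We remove all restrictions on the group and on the characteristic when the residue field is perfect.

\begin{thm}\label{thm1}
Let $Z$ be a twisted flag variety of a connected reductive $L$-group $G$. Assume one of the following:

$(\mathrm P)$ the field $k$ is perfect;

$(\mathrm T)$ for every $v\in\Omega_R$, the adjoint group of $G$ splits over a tamely ramified extension of the completion $L_v$.

If $Z(L_v)\ne\emptyset$ for every $v\in\Omega_R$, then $Z(L)\ne\emptyset$.
\end{thm}

The main case is (P). It includes, for instance, all groups of type $E_8$ in residue characteristic 2, 3 or 5, whatever the cohomological dimension of $k$. Case (T) is a by-product of the method and is the analogue of the theorem of Gille and Parimala. It applies to every quadratic form of rank $\ge3$ when $2\in R^*$, so Thm.~\ref{thm1} contains both theorems of \cite{Hu}.

\begin{coro}\label{coro}
Let $F$ be the function field of a smooth projective geometrically integral curve over a complete discretely valued field with perfect residue field. A twisted flag variety over $F$ has a rational point if it has a point over $F_v$ for every valuation $v$ attached to a prime divisor on a regular proper model of the curve.
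\end{coro}

Thm.~\ref{thm1} is the conjunction of the next two statements, in which $L_w^h$ denotes the henselization.

\begin{thm}\label{thm2}
Under the assumptions of Thm.~$\ref{thm1}$, one has $Z(L^h_w)\ne\emptyset$ for every valuation $w$ of $L$ dominating $R$.
\end{thm}

\begin{prop}\label{patch}
Let $k$ be arbitrary. A twisted flag variety $Z$ over $L$ such that $Z(L^h_w)\neq\emptyset$ for every valuation $w$ dominating $R$ has a rational point.
\end{prop}

Prop.~\ref{patch} is an adaptation of the patching arguments of \cite{HHK09,GP}. Most of the work goes into Thm.~\ref{thm2}. To a discrete valuation $v$ we attach a number $\delta(v)$ by optimizing over norms, in the spirit of Kempf and Ness. It is concave along segments of monomial valuations, and a valuation without local points forces its slope to drop. After suitable extensions of the constants, the total drop becomes larger than concavity allows. The use of convexity and integrality on a valuative tree is modelled on Kedlaya's work on connections \cite{Ke}. We also borrow the ideas of Luna's slices, Dwork's generic discs and MacLane's key polynomials.

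Valuations are written additively. We use freely that, for a valuation of rank 1, a smooth variety has a point over the henselization if and only if it has one over the completion.

\section{A Hensel lemma for cocharacters}

Let $G$ be an adjoint semisimple group over a field $F$. We call $G$ \emph{totally isotropic} if it has a cocharacter which is nontrivial in every simple factor of $G_{\ov F}$. Equivalently, the smooth projective scheme of parabolic subgroups containing no simple factor has an $F$-point. A cocharacter is \emph{short} if its weights on $\g=\mathrm{Lie}(G)$ lie in $[-2,2]$. Total isotropy is always witnessed by a short cocharacter: in each $F$-simple factor, take the coroot of a longest relative root.

Let $\Lambda$ be the image of $\Z$ in $F$, let $G_0$ be the split form of $G$ over $\Lambda$, and put $\mathbf A=\mathrm{Aut}(G_0)$. A \emph{frame} over an extension $C$ of $F$ is an isomorphism $G_C\cong G_{0,C}$. An $\mathbf A$-module $V_0$, free of finite rank over $\Lambda$, has a twisted form $V$ over $F$, and a frame identifies $V_C$ with $V_{0,C}$. The elements of $\Lambda[V_0]^{\mathbf A}$ define polynomial functions on $V$, which we call the \emph{invariants}. The group $\mathbf A$ is power reductive \cite{FK}. Thus the ring of invariants is finitely generated, and for an equivariant surjection of algebras, every invariant element of the target has a power which lifts to an invariant element.

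\begin{lemma}\label{git}
Let $C\supseteq F$ be an algebraically closed field with a nontrivial valuation ring $(\OO,\m)$, and let $x\in V_C$.

$(\mathrm i)$ If $f(x)\in\OO$ for all invariants $f$, then $x$ is integral in some frame.

$(\mathrm{ii})$ Let $x_0\in V_0$ be fixed by a maximal torus of $G_0$. If $f(x)\equiv f(x_0)\bmod\m$ for all invariants $f$, then $x\equiv x_0\bmod\m$ in some frame.
\end{lemma}
\begin{proof}
Fix a frame, and let $B$ be the image of the map $\OO[V_0]\to C[\mathbf A]$ given by $a\mapsto ax$. By flatness, $\OO[V_0]^{\mathbf A}=\OO\otimes\Lambda[V_0]^{\mathbf A}$. If $\m B=B$, then $B$ contains $1/\varpi$ for some $\varpi\in\m$. A power of $1/\varpi$ is then of the form $f(x)$ with $f\in\OO[V_0]^{\mathbf A}$, which is absurd. So the closed invariant set $\Spec B/\m B$ is not empty.

In case (ii) the orbit of the reduction $\ov x_0$ is closed, since its stabilizer contains a maximal torus. If it did not meet $\Spec B/\m B$, some $f\in\OO[V_0]^{\mathbf A}$ would reduce to $0$ on the former and to $1$ on the latter, contradicting $f(x)\equiv f(x_0)$. Hence $\ov x_0\in\Spec B/\m B$.

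Choose a point of $\Spec B/\m B$, equal to $\ov x_0$ in case (ii). It is the center of a valuation on the function field of a component of $\mathbf A_C$. The generic point of this component gives a frame as required over a valued extension of $C$. By the model completeness of algebraically closed valued fields \cite{Ro}, there is one over $C$.
\end{proof}

In small characteristic the derivative of a cocharacter carries too little information, so we use its 2-jet. Let $I$ be the augmentation ideal of $G$, let $\mathcal D=(I/I^3)^\vee$, and let $\g^{(2)}\subseteq\g\otimes\g$ be the space of symmetric tensors. Dualizing the multiplication gives an exact sequence
\[
0\longrightarrow\g\longrightarrow\mathcal D\overset{\partial}{\longrightarrow}\g^{(2)}\longrightarrow0 .
\]
For $X,Y\in\g$, the product of distributions $XY$ lies in $\mathcal D$, and $\partial(XY)=X\otimes Y+Y\otimes X$. Put $W=\mathcal D\oplus\mathrm{End}(\g)^5$, extend $\partial$ by zero, and set
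\[
J=\{(X,D)\in\g\oplus W\mid \partial D=X\otimes X\}.
\]
All these objects come from $G_0$. For a short cocharacter $\lambda$, write $\lambda(1+z)=1+H_\lambda z+D_\lambda z^2+\cdots$ as a series of distributions, and let $p_i$ be the projector of $\g$ onto the weight space $\g_i$. We obtain a point
\[
j(\lambda)=\bigl(H_\lambda,(D_\lambda,p_{-2},\dots,p_2)\bigr)\in J .
\]
From now on $\lambda_0$ denotes a short cocharacter of a split maximal torus of $G_0$. A cocharacter of $G$ has \emph{type} $\lambda_0$ if it equals $\lambda_0$ in some frame.

\begin{prop}\label{hensel}
Let $w$ be a nontrivial henselian valuation of $F$ and $x\in J(F)$. If $w\bigl(f(x)-f(j(\lambda_0))\bigr)>0$ for all invariants $f$, then $G$ has a cocharacter of type $\lambda_0$ over $F$.
\end{prop}
\begin{proof}
Let $C=\ov F$, with valuation ring $(\OO,\m)$. Given a short cocharacter $\lambda$, let $X_i$ and $D_i$ be the weight components of the projections of $x$ to $\g$ and to $\mathcal D$. Consider the following equations on $\lambda$:
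\begin{equation}\label{slice}
X_1=X_{-1}=0,\qquad D_2-X_2X_0=0,\qquad D_{-2}-X_0X_{-2}=0 .
\end{equation}
Say that $\lambda$ is \emph{adapted} in a frame if it satisfies \eqref{slice}, and $x$ is integral and congruent to $j(\lambda)$ in this frame. Then $\lambda$ is defined over $\OO$, because its projectors are integral and the adjoint representation of $G_0$ is a closed immersion.

\emph{Step 1. In a frame in which $x$ is integral with reduction $j(\ov\lambda)$, there is exactly one adapted cocharacter.}
The scheme of short cocharacters is smooth over $\OO$, with tangent space $\bigoplus_{i\ne0}\g_i$. Where $X_{\pm1}=0$, the last two expressions in \eqref{slice} are killed by $\partial$, so they lie in $\g_2$ and $\g_{-2}$. The number of equations is therefore the relative dimension. For $Y\in\g_i$, the relation $\lambda(1+z)Y=(1+z)^iY\lambda(1+z)$ gives
\[
[Y,H_\lambda]=-iY,\qquad [Y,D_\lambda]=-iYH_\lambda-\tbinom i2Y .
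\]
If we conjugate $j(\ov\lambda)$ infinitesimally by $\sum_{i\neq0} Y_i$, the four expressions in \eqref{slice} thus vary by $-Y_1$, $Y_{-1}$, $-Y_2$ and $Y_{-2}$. So the scheme of solutions is \'etale over $\OO$ at $\ov\lambda$, and Hensel's lemma applies.

\emph{Step 2. The adapted cocharacter does not depend on the frame.}
This is a first order statement about $C$. By \cite{Ro} we may prove it for a field with value group $\mathbb R$, equipped with a section $r\mapsto\varpi^r$ of the valuation. By the Cartan decomposition, we may assume that the two frames differ by $\mu(\varpi)$, where $\mu$ is a real cocharacter of the split torus. Decompose $x=\sum x_\chi$ under this torus and put
\[
x(r)=\sum\varpi^{r\langle\chi,\mu\rangle}x_\chi\qquad(0\le r\le1).
\]
This is $x$, read in a family of frames joining the given ones. As $x(0)$ and $x(1)$ are integral, all $x(r)$ are integral, and their reduction is independent of $r\in(0,1)$. For a fixed $\lambda$, being adapted is then an open condition on $r$. Taking $r$ small, we see that the common reduction has the form $j(\ov\lambda)$. By Step 1 there is a unique adapted $\lambda_r$ for each $r\in[0,1]$. It is locally constant in $r$, hence constant.

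By Lemma~\ref{git}(ii) and Step 1, there is an adapted cocharacter of type $\lambda_0$. It is an \'etale point of the $F$-scheme \eqref{slice}, so it is defined over a separable extension. Since $w$ is henselian, Step 2 shows that it is Galois invariant.
\end{proof}

\section{Gauges and their heights}

Let $v$ be a nontrivial valuation of $F$ with values in an ordered group $\Gamma$. A $\Gamma$-valued \emph{norm} on a vector space is a function of the form
\[
\alpha\Bigl(\sum x_ie_i\Bigr)=\min_i\,(v(x_i)+c_i).
\]
We call $(e_i)$ an \emph{orthogonal basis} with \emph{weights} $c_i\in\Gamma$. A norm induces norms on all tensor constructions and extensions of scalars. A nonzero vector may be exchanged for an $e_i$ at which the above minimum is reached. This has three consequences. Every flag is split by an orthogonal basis. For a vector $x$ and $c\in\Gamma$, there is a least norm $\alpha'\ge\alpha$ with $\alpha'(x)\ge c$. Two norms $\alpha\le\alpha'$ which agree on the top exterior power are equal.

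Let $n=\dim\g$, $W'=\ker(\partial\colon W\to\g^{(2)})$ and $n'=\dim W'$. Fix generators $\eta$ of $\bigwedge^n\g$ and $\omega$ of $\bigwedge^{n'}W'\subseteq\bigwedge^{n'}W$. Define $\iota\colon\g^{(2)}\to\bigwedge^{n'+1}W$ by $\iota(\partial D)=D\wedge\omega$. Fix also homogeneous generators $f_1,\dots,f_l$, of positive degree, of the invariants of $W^{\oplus\dim W}$.

A \emph{gauge} $\alpha$ is a pair of norms, one on $\g$ and one on $W$. It is \emph{admissible} if $\alpha(f_i)\ge0$ for all $i$, and \emph{balanced} if $\alpha(\iota)=\alpha(\omega)$. Its \emph{height} is
\[
h(\alpha)=\alpha(\omega)+n\,\alpha(\iota)+2\,\alpha(\eta).
\]
Adding a constant to the norm on $\g$ changes neither admissibility nor height. If $\Gamma$ is divisible, any gauge can be balanced in this way. For $\xi\in\g^{(2)}$ we have
\begin{equation}\label{lift}
\max_{\partial D=\xi}\alpha(D)=\alpha(\iota\xi)-\alpha(\omega).
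\end{equation}
So $\alpha(\iota)\ge\alpha(\omega)$ means that every $\xi$ has a lift $D$ with $\alpha(D)\ge\alpha(\xi)$.

A frame $b$ over a valued extension defines a balanced gauge $\alpha_b$, whose unit balls are the lattices coming from $G_0$. Since $\mathbf A$ acts on the top exterior powers of $\g$ and $W'$ by signs, there is an element $g\in F^*$, independent of $v$ and $b$, with $2h(\alpha_b)=v(g)$.

\begin{lemma}\label{adm}
A gauge $\alpha$ is admissible if and only if $\alpha\le\alpha_b$ on $W$ for some frame $b$ over a valued extension. In that case $2h(\alpha)\le v(g)$, and if $\alpha$ is balanced, then $\alpha\le\alpha_b$ on $\g$ as well.
\end{lemma}
\begin{proof}
Over an algebraically closed extension whose value group contains $\Gamma$, the space $W$ has an orthogonal basis with weights $0$. If $\alpha$ is admissible, apply Lemma~\ref{git}(i) to this basis. The converse is clear. If $\alpha$ is balanced, lifting $X\otimes X$ by \eqref{lift} gives $2\alpha(X)\le2\alpha_b(X)$. Hence $h(\alpha)=(n+1)\alpha(\omega)+2\alpha(\eta)\le h(\alpha_b)$. The general bound follows by balancing.
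\end{proof}

\begin{lemma}\label{delta}
Suppose that $v(F^*)$ is a discrete subgroup of $\Q$.

$(\mathrm i)$ The heights of the real-valued admissible gauges have a maximum $\delta(F,v)$, reached by a $\Q$-valued gauge. It lies in $\frac1Nv(F^*)$, where $N$ depends only on $G_0$. It is unchanged by completion and does not decrease under extensions of $F$.

$(\mathrm{ii})$ Let $F$ be complete, let $E\subseteq F$ be a closed subfield on which $v$ is nontrivial, and let $E'/E$ be a finite Galois extension with different $\mathfrak d$. Then $\delta(FE',v)\le\delta(F,v)+c\,v(\mathfrak d)$, where $c$ depends only on $G_0$. If $E'/E$ is tamely ramified, then $\delta(FE',v)=\delta(F,v)$.
\end{lemma}
\begin{proof}
(i) Fix the orthogonal bases. Maximizing $h$ over the admissible weights is a linear program. Its matrix belongs to a fixed finite set of integer matrices, and its constant terms lie in $v(F^*)$. Its value is at most $v(g)/2$. So the value is attained at rational weights and lies in $\frac1Nv(F^*)$, and among these values there is a largest one. The last assertions follow by approximating bases and by extending scalars.

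(ii) Let $(a_i)$ be an integral basis of $E'/E$ and $(a_i^*)$ its dual for the trace form. Then $v(a_i)+v(a_i^*)\ge-\epsilon$ with $\epsilon=v(\mathfrak d)$. In the tame case we can achieve $\epsilon=0$, using the products of an integral basis of the unramified part with the powers of a root of a uniformizer. For $\tau\in\Gal(E'/E)$, the sum $\sum a_i^*\tau(a_i)$ is $1$ if $\tau=1$ and $0$ otherwise.

The admissible gauges of maximal height over $FE'$ form a nonempty closed convex subset of the extended building of $\mathrm{GL}(\g)\times\mathrm{GL}(W)$. By the fixed point lemma \cite[\S3.2]{BT}, one of them, $\beta$, is invariant under $\Gal(FE'/F)$. Let $\alpha$ be its restriction to the $F$-rational vectors. It is a gauge because $F$ is complete and discretely valued. The identity $x=\sum a_i^*\Tr_{FE'/F}(a_ix)$ shows that $\beta-\epsilon\le\alpha\le\beta$ over $FE'$. So $\alpha$ is admissible and $h(\alpha)\ge h(\beta)-c\epsilon$.
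\end{proof}

Let $\alpha$ be balanced and admissible, and let $x=(X,D)\in\g\oplus W$ satisfy $\alpha(x)\ge0$. By Lemma~\ref{adm}, the quantities
\begin{equation}\label{near}
\alpha\bigl(D\wedge\omega-\iota(X\otimes X)\bigr)-\alpha(\omega),\qquad v\bigl(f(x)-f(j(\lambda_0))\bigr)
\end{equation}
are nonnegative, where $f$ runs over the invariants. We call $x$ a \emph{near jet} of type $\lambda_0$ if they are all positive. This property is unaffected by adding to $x$ a vector $x'$ with $\alpha(x')>0$.

\begin{prop}\label{jets}
Let $\alpha$ be a balanced admissible $\Gamma$-valued gauge.

$(\mathrm i)$ If $\alpha$ has a near jet of type $\lambda_0$, then $G$ has a cocharacter of type $\lambda_0$ over the henselization of $F$.

$(\mathrm{ii})$ If $G$ has a cocharacter $\lambda$ of type $\lambda_0$ over $F$, and $\alpha$ has maximal height among the admissible $\Gamma$-valued gauges, then $\alpha$ has a near jet of type $\lambda_0$.
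\end{prop}
\begin{proof}
(i) By \eqref{lift} we can correct $D$ so that $x\in J$. Then apply Prop.~\ref{hensel}.

(ii) Filter $\g$ and $W$ by the subspaces on which $\lambda$ has degree $\ge i$, and choose orthogonal bases splitting these filtrations. Replace each basis vector by its lowest homogeneous component, keeping its weight. This gives a graded gauge $\beta=\gr\,\alpha$. For homogeneous $x$, the value $\beta(x)$ is the maximum of $\alpha$ on the vectors with lowest component $x$.

If a tensor $\tau$ is fixed by $\lambda$, its nonzero coefficients in the new bases are among its coefficients in the old ones, so $\beta(\tau)\ge\alpha(\tau)$. Hence $\beta$ is admissible. By maximality, $\beta$ and $\alpha$ agree on $\omega$, $\iota$ and $\eta$. In particular $\beta$ is balanced. The equality for $\omega$ shows that the inequality $\gr(\alpha|_{W'})\le\beta|_{W'}$ is an equality:
\begin{equation}\label{strict}
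\gr(\alpha|_{W'})=\beta|_{W'} .
\end{equation}

Choose a frame $b$ with $\alpha\le\alpha_b$. By the Iwasawa decomposition, an element of the unipotent radical of the parabolic subgroup of $\lambda$ moves $b$ to a frame $b'$ in which $\lambda$ is integral. Then $\beta\le\gr\,\alpha_b=\alpha_{b'}$.

Write $j(\lambda)=(H,D^\circ)$, and let $(e_i)$ be an orthogonal basis of $\g$ for $\beta$. Let $\beta'\ge\beta$ be the least gauge with
\[
\beta'(H)\ge0\ \text{ in }\g,\qquad\beta'(D^\circ)\ge0\ \text{ and }\ \beta'(He_i)\ge\beta(e_i)\ \text{ in }W.
\]
We still have $\beta'\le\alpha_{b'}$, so $\beta'$ is admissible. The vectors $D^\circ$ and $He_i$ lift $H\otimes H$ and $H\otimes e_i+e_i\otimes H$. So $\beta'(\iota)\ge\beta'(\omega)$ by \eqref{lift}, and
\[
h(\beta')\ge(n+1)\beta'(\omega)+2\beta'(\eta)\ge(n+1)\beta(\omega)+2\beta(\eta)=h(\alpha).
\]
By maximality, $\beta'=\beta$ on $\g$ and on $W'$.

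Thus $\beta(H)\ge0$, and $H$ is the lowest component of some $X$ with $\alpha(X)\ge0$. Choose $D$ with $\partial D=X\otimes X$ and $\alpha(D)\ge0$. If the lowest component of $D$ has negative degree, it lies in the unit ball of $\beta|_{W'}$. By \eqref{strict} we can remove it by subtracting a vector of the unit ball of $\alpha|_{W'}$. Once no negative degree is left, the component of degree $0$ differs from $D^\circ$ by a vector of the unit ball of $\beta'|_{W'}=\beta|_{W'}$, which we remove in the same way. Now $x=(X,D)\in J$ and $\lim_{z\to0}\lambda(z)x=j(\lambda)$. So $x$ is a near jet.
\end{proof}

\section{Monomial valuations}

In this section and the next, $G$ is an adjoint semisimple $L$-group. We fix bases of $\g$ and $W$, scaled so that the $f_i$ and the invariants of $\g\oplus W$ have coefficients in $R$. We then scale $\omega$ and $\eta$ so that $\omega$, $\iota$, $\eta$ have coefficients in $R$ and $g\in R$.

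Let $A$ be a 2-dimensional regular local ring dominating $R$, with fraction field $F$, residue field $\kappa$ and regular parameters $s_1,s_2$. For $\rho>0$, let $v_\rho$ be the monomial valuation with $v_\rho(s_1)=1$ and $v_\rho(s_2)=\rho$. For rational $\rho$ put $\delta(\rho)=\delta(F,v_\rho)$. The fixed bases, with weights $0$, give the first of the inequalities
\begin{equation}\label{bound}
0\le\delta(\rho)\le v_\rho(g)/2 .
\end{equation}
We may also give $v_\rho(s_1)$ any fixed positive rational value. This rescales $\rho$ and $\delta$ together and does not affect slopes.

Let $\rho$ be rational. The graded ring of $A[1/s_1]$ for $v_\rho$ is $S=\kappa[s_1^{\pm1},s_2]$, and its homogeneous ideals are principal. Let $B_\rho$ be obtained from $A[1/s_1]$ by inverting the elements whose initial form is a unit of $S$. It has the same graded ring.

\begin{lemma}\label{bases}
$(\mathrm i)$ Let $\alpha_1,\alpha_2$ be $\Q$-valued norms on $F^d$ for the $s_1$-adic and the $s_2$-adic valuation. Then $A[1/s_1s_2]^d$ has a basis which is orthogonal for both.

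$(\mathrm{ii})$ Every norm on $F^d$ for $v_\rho$ has an orthogonal basis which is a basis of $B_\rho^d$.
\end{lemma}
\begin{proof}
(i) Let $N$ be a common denominator of the weights. The ring $A'=A[z_1,z_2]/(z_1^N-s_1,z_2^N-s_2)$ is regular local and graded by $(\Z/N)^2$. The vectors of $A'[1/z_1z_2]^d$ on which both norms are nonnegative form a graded reflexive $A'$-module. It is free, since $A'$ is regular of dimension 2, and we may extract a basis from a homogeneous generating set. This basis is orthogonal for both norms. Dividing its members by monomials in $z_1,z_2$ gives the required basis.

(ii) Call a norm good if it has such a basis. If $\alpha$ is good, any graded flag of $\gr_\alpha F^d$ is split by a homogeneous basis of the $S$-module $\gr_\alpha B_\rho^d$. Such a basis lifts to an orthogonal basis of $B_\rho^d$. So in the building of $\mathrm{GL}_d$, a closed chamber which contains a good norm consists of good norms. Good norms exist, and any two chambers are joined by a gallery.
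\end{proof}

A nonzero homogeneous prime $Q$ of $S$ defines a valuation $\wt v_Q(f)=(v_\rho(f),\ord_Q\ov f)$ with values in the lexicographic product $\Q\times\Z$, where $\ov f$ is the initial form. Let $\deg Q$ be the degree in $s_2$ of a generator. Put $Q_0=(s_2)$, and add a symbol $Q_\infty$ of degree 1 with $\ord_{Q_\infty}=-\deg_{s_2}$. Then $\sum_Q\deg Q\cdot\ord_Q=0$.

We call a prime $Q$ \emph{singular} if $(F,\wt v_Q)$ has an admissible $\Q\times\Z$-valued gauge of height $(\delta(\rho),h')$ with $h'\ge1$.

The second components of $\wt v_{Q_0}(f)$ and $\wt v_{Q_\infty}(f)$ are the right derivative and minus the left derivative of $r\mapsto v_r(f)$ at $\rho$. Replacing weights $(c,c')$ by $c+\epsilon c'$, we obtain the following:

$(*)$ an admissible $\Q\times\Q$-valued gauge for $\wt v_{Q_0}$ of height $(h,h')$ gives, for small $\epsilon>0$, an admissible gauge for $v_{\rho+\epsilon}$ of height $h+\epsilon h'$.

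Let $\alpha$ be an admissible $\Q$-valued gauge for $v_\rho$, with bases as in Lemma~\ref{bases}(ii) and weights $c_i$. For each prime $Q$, the weights $(c_i,0)$ define a gauge for $\wt v_Q$, which we call the \emph{flat refinement}. Its values on the $f_i$, $\omega$, $\iota$ and $\eta$ have nonnegative second components, because these tensors have coefficients in $B_\rho$. In particular it is admissible.

\begin{prop}\label{concave}
The function $\delta$ is concave and nondecreasing on $\Q_{>0}$. If a prime $Q\ne Q_0$ is singular at $\rho$, the slope of $\delta$ drops by at least $\deg Q$ at $\rho$.
\end{prop}
\begin{proof}
Call an interval $[a/b,a'/b']$ \emph{unimodular} if $a'b-ab'=1$. Its ends correspond to two divisors which cross on a toric blow-up of $\Spec A$. Take admissible $\Q$-valued gauges of maximal height at the two ends, and apply Lemma~\ref{bases}(i) to the local ring at the crossing point. Interpolating the weights linearly, we get gauges $\alpha_r$ for all $v_r$ in the interval. If $f\in F$ is regular near the crossing point outside the two divisors, then $r\mapsto v_r(f)$ is concave on the interval. So $r\mapsto\alpha_r(\tau)$ is concave for $\tau=f_i,\omega,\iota,\eta$. Hence $\alpha_r$ is admissible, and $h(\alpha_r)$ lies on or above the chord of $\delta$.

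Let $[\rho_-,\rho]$ and $[\rho,\rho_+]$ be unimodular, and let $\mu_-$, $\mu_+$ be the slopes of the two chords. Let $\alpha$ be an admissible $\Q$-valued gauge of height $\delta(\rho)$. If a singular prime $Q_1\ne Q_0$ is given, we take for $\alpha$ the first component of a gauge witnessing this. For every $Q$ we choose an admissible gauge $\wt\alpha_Q=(\alpha,\alpha_Q')$ for $\wt v_Q$, of height $(\delta(\rho),h'_Q)$, as follows. At $Q_0$ and $Q_\infty$ we take the germs of the families $\alpha_r$ constructed from $\alpha$ on the two intervals, so that $h'_{Q_0}\ge\mu_+$ and $h'_{Q_\infty}\ge-\mu_-$. At $Q_1$ we take the given gauge. At the other primes we take the flat refinement, so that $h'_Q\ge0$.

Write $\rho=a/b$ in lowest terms and $u=s_2^b/s_1^a$. Each homogeneous piece of $\gr_\alpha\g$ or $\gr_\alpha W$ is a vector space over $\kappa(u)$, on which $\alpha'_Q$ is a norm for $\ord_Q$. For $Q\ne Q_0,Q_\infty$ these norms are integer-valued, and together they define a lattice over $\kappa[u,u^{-1}]$. By the Birkhoff decomposition, this lattice has a basis which is orthogonal for the two remaining norms. Do this in one degree from each class modulo $v_\rho(F^*)$, and lift. We get bases of $\g$ and $W$ which are orthogonal for all $\wt\alpha_Q$. Their weights are $(c_i,\gamma_i^0)$ at $Q_0$, $(c_i,\gamma_i^\infty)$ at $Q_\infty$, and $(c_i,0)$ elsewhere. Put $\gamma=\gamma^0+\gamma^\infty$.

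In these bases, a tensor $\tau$ has $\alpha(\tau)=\min\,(v_\rho(\tau_\nu)+\chi_\nu(c))$, where the $\tau_\nu$ are its coefficients and the $\chi_\nu$ are linear forms. Let $\nu$ be an index at which the minimum is reached. For each $Q$, the sum of $\ord_Q\ov\tau_\nu$ and of the value of $\chi_\nu$ on the second weights at $Q$ is at least $\alpha_Q'(\tau)$. Summing over $Q$ gives
\[
\chi_\nu(\gamma)\ge\sum_Q\deg Q\cdot\alpha'_Q(\tau).
\]
Therefore, for small $\epsilon>0$, the weights $c+\epsilon\gamma$ define an admissible gauge for $v_\rho$ of height at least $\delta(\rho)+\epsilon\sum_Q\deg Q\cdot h'_Q$. So the last sum is not positive. This gives $\mu_-\ge\mu_+$, and $\mu_--\mu_+\ge\deg Q_1$ if $Q_1$ is given.

Every finite subset of $\Q_{>0}$ is part of a unimodular subdivision, so $\delta$ is concave. Being nonnegative, it is nondecreasing. Letting $\rho_\pm$ tend to $\rho$ gives the last assertion.
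\end{proof}

\begin{prop}\label{disc}
Let $\rho$ be rational, and assume that $G$ is totally isotropic over the completion $F_{v_\rho}$. Let $(M,w)$ be a complete field with a real valuation, and let $A\to\OO_M$ be a local homomorphism, injective on $R$, with $w(s_1)=v_\rho(s_1)$ and $w(s_2)\ge\rho$. Let $Q$ be the kernel of the induced graded map $S\to\gr\,M$. If $G_M$ is not totally isotropic, then $Q$ is nonzero and singular.
\end{prop}
\begin{proof}
If $Q=0$, then $M$ contains $F_{v_\rho}$. Suppose that $Q$ is nonzero and not singular. Let $\alpha$ be a balanced admissible $\Q$-valued gauge of height $\delta(\rho)$, and let $\wt\alpha$ be its flat refinement at $Q$. The second components of $\wt\alpha(\omega)$, $\wt\alpha(\iota)$ and $\wt\alpha(\eta)$ must vanish. So $\wt\alpha$ is balanced and has maximal height among the admissible $\Q\times\Z$-valued gauges, over $F$ and hence over $F_{v_\rho}$. By Prop.~\ref{jets}(ii) it has a near jet $x$ over $F_{v_\rho}$, whose type witnesses total isotropy. Every nonzero homogeneous element of $S/Q$ is invertible, so we may modify $x$ to have its coordinates in $B_\rho$.

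The map $A\to M$ extends to $B_\rho$. For $f\in B_\rho$ and $c\in\Q$, if $\wt v_Q(f)+(c,0)$ is zero (resp.\ positive), then so is $w(f)+c$. Consequently the bases and weights of $\alpha$ define a balanced admissible gauge over $M$, and the image of $x$ is a near jet for it. By Prop.~\ref{jets}(i), $G_M$ is totally isotropic.
\end{proof}

\begin{prop}\label{irr}
If $G$ is totally isotropic over $F_{v_\rho}$ for all rational $\rho>0$, then the same holds for all real $\rho>0$.
\end{prop}
\begin{proof}
Let $\rho$ be irrational, and consider unimodular intervals shrinking to $\rho$. By Lemma~\ref{delta}(i), the chords of $\delta$ over them are affine functions with coefficients in $\frac1N\Z$. These coefficients are bounded by concavity. So one chord occurs infinitely often, and $\delta$ is affine on some unimodular interval $[\rho_1,\rho_2]$ containing $\rho$.

Construct $\alpha_r$ on this interval as in Prop.~\ref{concave}, starting from balanced gauges. Then $h(\alpha_r)=\delta(r)$ for rational $r$. The three concave summands of $h(\alpha_r)$ are therefore affine, and all $\alpha_r$ are balanced. By $(*)$, the germ $\wt\alpha$ of this family at $\rho_1$ has maximal height among the admissible $\Q\times\Q$-valued gauges for $\wt v_{Q_0}$. So it has a near jet $x$ over $F_{v_{\rho_1}}$, whose type witnesses total isotropy.

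Write $x=\sum x_ie_i$ in the common orthogonal bases. We may discard the terms with $\wt\alpha(x_ie_i)>0$, and replace each remaining $x_i$ by its leading term, a unit of $A$ times a Laurent monomial in $s_1,s_2$. Then $\alpha_r(x_ie_i)=0$ for all $r$. The quantities \eqref{near} for $\alpha_r$ are now concave nonnegative functions of $r$, and they are positive just to the right of $\rho_1$. So they are positive at $\rho$, and Prop.~\ref{jets}(i) applies.
\end{proof}

\section{Valuations of rational rank one}

This section is devoted to the following statement.

\begin{prop}\label{main}
Let $T$ be a complete discrete valuation ring with perfect residue field $k$, and $R=T[\![y]\!]$. Assume that $G$ is totally isotropic over $L_v$ for every $v\in\Omega_R$ dominating $R$. Let $w$ be a $\Q$-valued valuation dominating $R$, with residue field algebraic over $k$. Then $G$ is totally isotropic over $M=L_w$.
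\end{prop}

We suppose throughout that $G_M$ is not totally isotropic. Let $K$ be the fraction field of $T$ and $t$ a uniformizer, with $w(t)=1$. The field $K(y)$ is dense in $M$. Extend $w$ to $\ov M\supseteq\ov K$.

A disc $D=D(z,\rho)=\{z'\in\ov K\mid w(z'-z)\ge\rho\}$, with $w(z)>0$ and $\rho\in\Q_{>0}$, has a Gauss valuation
\[
v_D\Bigl(\sum c_i(y-z)^i\Bigr)=\min_i\,(w(c_i)+i\rho).
\]
It induces on $L$ an element of $\Omega_R$ dominating $R$. For $E/K$ finite, let $\delta_E(D)$ be the invariant $\delta$ of $G$ over the completion of $E(y)$ at $v_D$. For an infinite algebraic extension, take the supremum over the finite subextensions. It is at most $v_D(g)/2$. For $\sigma\in\mathrm{Aut}(\ov K/K)$ we have $\delta_{\sigma E}(\sigma D)=\delta_E(D)$.

By the assumptions on $w$, the supremum $r\in(0,\infty]$ of $w(y-z)$ for $z\in\ov K$ is not attained. For rational $\rho\in(0,r)$, consider the disc
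\[
D_\rho=\{z\in\ov K\mid w(y-z)\ge\rho\}.
\]
Let $K_\infty$ be the separable closure of $K$ in $M$. An element $\sigma\in\mathrm{Aut}(\ov K/K)$ stabilizes all $D_\rho$ if and only if it fixes $K_\infty$ pointwise. Indeed, if it fixes $K_\infty$, it extends to an $M$-automorphism of $\ov M$. Conversely, if it stabilizes all $D_\rho$, it defines an isometry of $\ov K(y)$ fixing $y$, whose extension to the completion is trivial on $M$.

Let $m(\rho)$ be the least degree over $K_\infty$ of an element of $D_\rho$. This is a nondecreasing function of $\rho$.

\begin{proof}[Proof of Prop.~$\ref{main}$ $($Part I$)$]
Here we assume that $m(\rho)$ is unbounded. Then $w(M^*)$ is dense in $\mathbb R$. Otherwise $M$ would be finite over the closure of $K_\infty$, which has the same residue field because $k$ is perfect, and $m(\rho)$ would be bounded by the continuity of roots.

Up to a unit, $g$ is the product of a power $t^e$ and of a distinguished polynomial of degree $d$. Choose $\rho$ with
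\[
m:=m(\rho)>\max(1,\,d+e/\rho).
\]
Let $z\in D_\rho$ have degree $m$ over $K_\infty$, with minimal polynomial $\phi$. All roots of $\phi$ lie in $D_\rho$. Let $E\subseteq K_\infty$ be a finite extension of $K$ containing the coefficients of $\phi$.

Let $M'$ be the completion of $M(u)$ for the Gauss extension of $w$ with $w(u)=\rho$. A smooth $M$-variety with an $M'$-point has an $M$-point. Indeed, by Hensel's lemma it suffices to solve finitely many strict inequalities between valuations of polynomials. A solution in $M'$ can be moved into $M(u)$. It can then be specialized at an element of $M$ whose valuation is close to $\rho$ and different from $\rho$. Thus $G_{M'}$ is not totally isotropic.

Put $a=y-u$, and let $K'$ be the closure of $E(a)$ in $M'$. For $f\in E[y]$, the initial form of $f(a)$ is a polynomial in $u$ over $\gr\,M$, whose degree is the number of roots of $f$ in $D_\rho$. Write $f=\sum f_i\phi^i$ with $\deg f_i<m$. A nonzero $f_i$ has no root in $D_\rho$, so the initial form of $f_i(a)\phi(a)^i$ has degree $im$. It follows that
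\[
w(f(a))=\min_i\,\bigl(w(f_i(z))+im\rho\bigr),
\]
so $K'$ is discretely valued. It also follows that the initial form of every element of $K'^*$ has degree divisible by $m$. Hence the initial forms of $1,u,\dots,u^{m-1}$ are linearly independent over $\gr\,K'$.

We apply the previous section to $A=\OO_{K'}[\![u]\!]$, with $s_1$ a uniformizer of $K'$ and $s_2=u$. Here $R$ is embedded by $y\mapsto a+u$. The valuation $v_\rho$ induces $v_{D_\rho}$ on $L$, because $w(a-z)\ge\rho$. By Prop.~\ref{disc}, the map $A\to\OO_{M'}$ gives a singular prime $Q$ at $\rho$. By the linear independence, $\deg Q\ge m>1$. So the slope of $\delta$ drops by at least $m$ at $\rho$, by Prop.~\ref{concave}. But $\delta$ is concave, nonnegative and nondecreasing. Hence this drop is at most $\delta(\rho)/\rho$, which is at most $d+e/\rho$ by \eqref{bound}. This is a contradiction.
\end{proof}

From now on $m(\rho)$ is bounded, with final value $m$. Then $K_\infty/K$ is infinite. Otherwise $w$ would be a norm on the polynomials of degree $\le m$ over the complete discretely valued field $K_\infty$, and would reach a maximum on the monic ones of degree $m$. The value of such a polynomial is less than $mr$, and the minimal polynomial of an element of $D_\rho$ of degree $m$ has value at least $m\rho$. So there is no such maximum.

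Let $\mathbf K$ be the compositum of $K_\infty$ with the maximal tamely ramified extension of $K$. The function $m(\rho)$ does not change if degrees are taken over $\mathbf K$. Indeed, a monic polynomial $\psi$ has all its roots in $D_\rho$ if and only if $v_{D_\rho}(\psi)\ge\rho\deg\psi$. If this holds for $\psi$ over a finite tame Galois extension of $K_\infty$, it holds for $\Tr(\theta\psi)$, where $\theta$ is an integral element of trace $1$.

Fix $z_0$ of degree $m$ over $K_\infty$ such that $\rho_1=w(y-z_0)$ satisfies $m(\rho_1)=m$. Let $\phi_0$ be its minimal polynomial.

\begin{lemma}\label{ring}
Let $\phi\in\mathbf K[y]$ be monic of degree $m$, and let $z$ be a root. Assume that $w(y-z)>\rho_1$ and that all roots lie in $D(z,\rho_2)$, where $\rho_2>\rho_1$. Let $E\subseteq\mathbf K$ be a finite extension of $K$ containing the coefficients of $\phi_0$ and $\phi$.

Then there is a complete regular local ring $A(E,\phi)$ dominating $R$, with regular parameters $s_1\in E[y]$ and $s_2=\phi/(\phi_0-\phi)$, with the following property. For $\rho_1<\rho\le\rho_2$, the monomial valuation with values $w(s_1(z))$ and $m(\rho-\rho_1)$ on $s_1$ and $s_2$ induces $v_{D(z,\rho)}$ on the dense subfield $E(y)$.

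If $E\subseteq K_\infty$ and $z\in D_{\rho_2}$, the inclusion $E(y)\subseteq M$ induces a local homomorphism $A(E,\phi)\to\OO_M$.
\end{lemma}
\begin{proof}
A nonzero $f\in E[y]$ of degree $<m$ has no root in $D_{\rho_1}=D(z,\rho_1)$. As in Part I, for $\rho_1\le\rho\le\rho_2$ and $\deg f_i<m$ we get
\begin{equation}\label{expand}
v_{D(z,\rho)}\Bigl(\sum f_i\phi^i\Bigr)=\min_i\,\bigl(w(f_i(z))+im\rho\bigr).
\end{equation}
Note that $\phi_0-\phi$ has degree $<m$ and that $w(\phi_0(z))=m\rho_1$. Choose $s_1$ of degree $<m$ such that $s_1(z)$ is a uniformizer of $E(z)$, and let $\kappa$ be the residue field of $E(z)$.

Let $B$ be the ring of those $f\in E(y)$ which have no pole in $D_{\rho_1}$ and satisfy $v_{D_{\rho_1}}(f)\ge0$. A function without zero or pole in this disc has the same initial form as its value at $z$. So \eqref{expand} shows that $B/s_1B$ is the polynomial ring $\kappa[s_2]$. Thus $s_1,s_2$ is a regular sequence generating a maximal ideal. The completion $A(E,\phi)$ of $B$ at this ideal has graded ring $\kappa[s_1,s_2]$, so it is regular of dimension 2. Its maximal ideal contains $t$ and $y$, so it receives a map from $R$.

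For $\rho_1<\rho\le\rho_2$, the valuation $v_{D(z,\rho)}$ is nonnegative on $B$ and has the stated values on $s_1,s_2$. By \eqref{expand} the initial forms of $s_1,s_2$ are algebraically independent over $\kappa$. So its continuous extension is the monomial valuation, and in particular $R$ injects. In the last case, $w$ is nonnegative on $B$ and positive on $s_1,s_2$, which gives the homomorphism.
\end{proof}

The next lemma is where the perfectness of $k$ is essential.

\begin{lemma}\label{conj}
For every finite extension $E_0\subseteq K_\infty$ of $K$, there is $\sigma\in\mathrm{Aut}(\ov K/E_0)$, nontrivial on $K_\infty$, such that $\delta_{K_\infty}(\sigma D)=\delta_{K_\infty}(D)$ for all discs $D$. Moreover, either $\sigma\mathbf K=\mathbf K$, or $k$ has characteristic $p>0$ and $w(\mathbf K^*)=\Q$.
\end{lemma}
\begin{proof}
By Lemma~\ref{delta}(ii), $\delta_{K_\infty}=\delta_{\mathbf K}$. So any $\sigma$ which stabilizes $\mathbf K$ and is nontrivial on $K_\infty$ will do. We may therefore assume that $\mathbf K/E_0$ is not Galois. Let $\wt K$ be its Galois closure, $\GG=\Gal(\wt K/E_0)$ and $\HH=\Gal(\wt K/\mathbf K)$. Then $\HH\ne1$ lies in the wild inertia group $P$ and contains no nontrivial normal subgroup of $\GG$. We use the upper ramification filtration (\cite[Chap.~IV]{Se}, \cite[\S1.1]{Wi}). Put $u^*=\sup\{u\mid\GG^u\ne1\}\in(0,\infty]$.

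Suppose that $u^*$ is finite and $\GG^{u^*}\ne1$. In a finite Galois extension, the last nontrivial wild ramification group is central in the wild inertia group. So $\GG^{u^*}$ is central in $P$. Any $\sigma\in\GG^{u^*}\setminus\HH$ normalizes $\HH$, and hence stabilizes $\mathbf K$. It is nontrivial on $K_\infty$ because it is trivial on the tame extensions of $K$.

Otherwise $\bigcap_{u<u^*}\GG^u=1$. For $0<u<u^*$, the subgroup $\HH\cap\GG^u$ then has infinite index in $\GG^u$. If not, it would contain the nontrivial normal subgroup $\GG^{u'}$ for some $u'<u^*$, by compactness. For $E\subseteq K_\infty$ finite over $E_0$, put $\GG_E=\Gal(\wt K/E)$. We have shown that $i_E=[\GG^u:\GG^u\cap\GG_E]$ tends to infinity with $E$. It is a power of $p$ dividing the ramification index $e_E$ of $E/E_0$, so $w(\mathbf K^*)=\Q$.

Let $E_1\subseteq\wt K$ be finite Galois over $E_0$, and choose $u\in(0,u^*)$ such that $\GG^u$ is trivial on $E_1$. The upper breaks of $EE_1/E$ are at most
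\[
\psi_{E/E_0}(u)=\int_0^u\frac{e_E\,dx}{[\GG^x:\GG^x\cap\GG_E]}\le\frac{u\,e_E}{i_E}.
\]
For the normalized valuation of $E$, the different of $EE_1/E$ has value at most $1+\psi_{E/E_0}(u)$. Its value for $w$ is thus at most $(1+u)/i_E$, which tends to $0$. By Lemma~\ref{delta}(ii), $\delta_{\wt K}=\delta_{K_\infty}$. So every $\sigma$ which is nontrivial on $K_\infty$ will do.
\end{proof}

\begin{proof}[Proof of Prop.~$\ref{main}$ $($Part II$)$]
Put $\Delta(\rho)=\delta_{K_\infty}(D_\rho)$ for rational $\rho\in(\rho_1,r)$. By Lemma~\ref{ring} and Prop.~\ref{concave}, on each interval $(\rho_1,\rho_2]$ this is a limit of concave nondecreasing functions. So $\Delta$ is concave and nondecreasing. We will show that for every $\rho'\in(\rho_1,r)$ its slope drops by at least $1$ at some $\rho^*\in[\rho',r)$. This is impossible for such a function.

The stabilizer of $D_{\rho'}$ in $\mathrm{Aut}(\ov K/K)$ is open and contains $\mathrm{Aut}(\ov K/K_\infty)$. Choose $\sigma$ in it as in Lemma~\ref{conj}. Then $\sigma D_{\rho_2}\ne D_{\rho_2}$ for some $\rho_2$. Take $z\in D_{\rho_2}$ of degree $m$ over $K_\infty$, with minimal polynomial $\phi$, and put $\rho^*=w(z-\sigma z)$. We have $\rho'\le\rho^*<\rho_2$.

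There is a monic $\phi'\in\mathbf K[y]$ of degree $m$ whose roots all lie in $\sigma D_{\rho_3}$ for some $\rho_3>\rho^*$. If $\sigma\mathbf K=\mathbf K$, take $\phi'=\sigma\phi$. Otherwise $\mathbf K$ has the same value group and residue field as $\ov K$, and $m$ is a power of $p$. Choose $c\in\mathbf K$ with the same initial form as $\phi(\sigma z)$, and take $\phi'=\phi-c$. Its initial form on $D_{\rho^*}$ is that of $(y-z)^m-(\sigma z-z)^m$, hence that of $(y-\sigma z)^m$, as required.

Let $E\subseteq K_\infty$ be any finite extension of $K$ containing the coefficients of $\phi_0$ and $\phi$, and so large that those of $\phi'$ lie in a finite tame Galois extension $E'$ of $E$. Apply Prop.~\ref{disc} to $A(E,\phi)\to\OO_M$, at the monomial valuation inducing $v_{D_{\rho^*}}$. As $\rho_2>\rho^*$, we find that the prime generated by the initial form $\ov\phi$ is singular.

The valuation $v_{D_{\rho^*}}$ is also monomial for $A(E',\phi')$. The polynomial $\phi-\phi'$ has degree $<m$ and value $m\rho^*$. So in the graded ring attached to $A(E',\phi')$, the form $\ov\phi$ generates a prime $Q\ne Q_0$ of degree 1. By \eqref{expand}, $\wt v_Q$ extends the rank 2 valuation of $E(y)$ defined by $\ov\phi$. Moreover $\delta_{E'}=\delta_E$ by Lemma~\ref{delta}(ii). Extending scalars from $E(y)$ to $E'(y)$ therefore shows that $Q$ is singular. By Prop.~\ref{concave}, the function
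\[
\rho\longmapsto\delta_E(\sigma D_\rho)+\max(0,\rho-\rho^*)
\]
is concave on $(\rho_1,\rho_3]$. As $E$ grows, $\delta_E(\sigma D_\rho)$ tends to $\delta_{K_\infty}(\sigma D_\rho)=\Delta(\rho)$. So the slope of $\Delta$ drops by at least $1$ at $\rho^*$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}

If $w$ has rank 2, it has a coarsening $v\in\Omega_R$, and $L_w^h\supseteq L_v^h$. So we may assume that $w$ has rank 1 and does not belong to $\Omega_R$. Its residue field is then algebraic over $k$.

We first reduce to a statement about isotropy. Suppose that $Z(L_w^h)=\emptyset$. A minimal parabolic subgroup $P$ of $G$ over $L_w^h$ is defined over a finite subextension $L_1$. Write the adjoint group of its Levi quotient as $\prod_iR_{L'_i/L_1}H_i$, with $H_i$ absolutely simple. Each $H_i$ is anisotropic over a compositum $L_i'L_w^h$. The type of $Z$ does not contain that of $P$, so it induces a proper type on some factor, say the one of index $i$. Over any extension of $L'_i$ where $Z$ has a point, $P$ contains a minimal parabolic subgroup, which lies in a parabolic subgroup of the type of $Z$. So $H_i$ is isotropic over such an extension. The normalization of $R$ in $L'_i$ and the group $H_i$ inherit (P) or (T). It therefore suffices to prove the following:

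\emph{If an absolutely simple adjoint group $G$ is isotropic over $L_v$ for all $v\in\Omega_R$, and $(\mathrm P)$ or $(\mathrm T)$ holds, then $G$ is isotropic over $L_w$.}

\medskip
Case (1). The valuation $w$ has rational rank 2. Choose two functions with independent values, and a regular model on which their divisors together have normal crossings. At the center of $w$ we get regular parameters with independent values. So $w$ is monomial, and Prop.~\ref{irr} applies.

\medskip
Case (2). The valuation $w$ is $\Q$-valued and (T) holds. On a suitable regular model, $g$ is a unit times a monomial in regular parameters $s_1,s_2$ at the center of $w$. Normalize $w(s_1)=1$. By Lemmas~\ref{adm} and \ref{delta}(ii), $\delta(\rho)=v_\rho(g)/2$, which is affine. So no prime $Q\ne Q_0$ is singular, by Prop.~\ref{concave}. Apply Prop.~\ref{disc} with $\rho=w(s_2)$.

\medskip
Case (3). The valuation $w$ is $\Q$-valued and the natural map $\wh R\to L_w$ has a kernel $\mathfrak p\ne0$. Here the completion $\wh R$ is a normal domain, $\mathfrak p$ has height 1 and $g\notin\mathfrak p$. On a suitable regular model of $\wh R$, the strict transform of $\mathfrak p$ has equation $s_2=0$ at its closed point, and $g$ is a unit times a power of $s_1$ there. The rational monomial valuations at this point restrict to elements of $\Omega_R$. By \eqref{bound} the concave function $\delta$ is bounded, so its slope is less than $1$ for large $\rho$. By $(*)$, $Q_0$ is not singular for such $\rho$. The local ring maps to $L_w$ with $s_2\mapsto0$, and Prop.~\ref{disc} applies.

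\medskip
Case (4). The valuation $w$ is $\Q$-valued, the fraction field $\wh L$ of $\wh R$ embeds in $L_w$, and (P) holds. By the Cohen--Gabber structure theorem \cite[Exp.~IV]{ILO}, $\wh R$ is finite and generically \'etale over a ring $R_0=T[\![y]\!]$, where $T$ is a complete discrete valuation ring with residue field $k$. Let $L_0$ be the fraction field of $R_0$. If $v\in\Omega_{R_0}$ dominates $R_0$, each extension of $v$ to $\wh L$ restricts to an element of $\Omega_R$. So the Weil restriction $R_{\wh L/L_0}(G_{\wh L})$ satisfies the hypothesis of Prop.~\ref{main}. It is therefore totally isotropic over the closure of $L_0$ in $L_w$. Hence $G$ is isotropic over $L_w$.\qed

\section{End of the proof}

\begin{proof}[Proof of Prop.~$\ref{patch}$]
We may assume that $G$ is adjoint. For $w$ dominating $R$, the henselization of $\OO_w$ is the union of the henselized local rings at the centers of $w$ on regular models. So $Z$ has a point over the function field of an \'etale neighborhood, with trivial residue extension, of such a center. The residue extension stays trivial on an open subset of the closure of that center. The space of valuations dominating $R$ is compact for the constructible topology. Hence there is a regular projective model $\mathcal X$, whose closed fiber $X$ is a curve, such that $Z$ has a point over the fraction field of $\OO^h_{\mathcal X,P}$ for every $P\in X$. By Artin--Popescu approximation \cite{Po}, we may now replace $R$ by its completion.

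Since the intersection form on $X$ is negative definite, there is an ample invertible ideal $\mathcal I\subseteq\OO_{\mathcal X}$ with zero set $X$. Let $U\subseteq X$ be a small dense affine open subset, with finite complement $\Sigma$. Let $R_1$ be the ring of $\mathcal I$-adic formal functions along $U$, and $R_2=\prod_{P\in\Sigma}\wh\OO_{\mathcal X,P}$. Let $R_{12}$ be the product of the completed localizations of $R_2$ at the minimal primes over $\mathcal I$. For $n<n'$ there is an exact sequence
\[
0\to H^0(\mathcal I^n/\mathcal I^{n'})\to\frac{\mathcal I^nR_1}{\mathcal I^{n'}R_1}\oplus\frac{\mathcal I^nR_2}{\mathcal I^{n'}R_2}\to\frac{\mathcal I^nR_{12}}{\mathcal I^{n'}R_{12}}\to H^1(\mathcal I^n/\mathcal I^{n'})\to0 .
\]
The theorem on formal functions gives $R_1\cap R_2=R$. Ampleness gives
\begin{equation}\label{sum}
\mathcal I^nR_{12}=\mathcal I^nR_1+\mathcal I^nR_2+\mathcal I^{n+1}R_{12}\qquad(n\gg0).
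\end{equation}
Let $F_1,F_2,F_{12}$ be the tensor products of these rings with $L$, so that $F_1\cap F_2=L$. They are finite products of fields. Indeed, a height 1 prime of $R_1$ or $R_2$ either contains $\mathcal I$ or has a quotient which is finite over $R$ of dimension 1, and in both cases it meets $R\setminus\{0\}$.

We have $Z(F_2)\ne\emptyset$. If $U$ is small enough, the \'etale neighborhoods of the generic points of $X$ have sections over $U$. These lift to $R_1$, so there is a point $z_1\in Z(F_1)$. A twisted flag variety with a rational point is smooth and rational. By weak approximation, we can choose $z_2\in Z(F_2)$ arbitrarily close to $z_1$ in $Z(F_{12})$. The orbit map of $z_1$ is smooth, so $z_1=\gamma z_2$ with $\gamma\in G(F_{12})$ arbitrarily close to $1$.

There is a rational map $\psi\colon\mathbb A^{\dim G}_L\dashrightarrow G$, \'etale at $0$, with $\psi(0)=1$. This is Raghunathan's construction, used also in \cite[\S3]{GP}. A maximal torus is a smooth quotient of a quasi-trivial torus, and since $G$ is adjoint, finitely many $G(L)$-conjugates of its Lie algebra span $\g$. One multiplies the resulting maps and restricts to a suitable affine subspace.

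Near the origin over $F_{12}$ we have $\psi(x_1)^{-1}\psi(x_2)=\psi(\Phi(x_1,x_2))$, where $\Phi$ is analytic with linear part $x_2-x_1$. Write $\gamma=\psi(a)$ with $a$ small. If $x_1,x_2$ are small and $\Phi(x_1,x_2)\equiv a\bmod\mathcal I^n$, then \eqref{sum} gives corrections in $\mathcal I^nR_1$ and $\mathcal I^nR_2$ after which the congruence holds modulo $\mathcal I^{n+1}$. In the limit we get $x_i$ over $R_i$ with $\Phi(x_1,x_2)=a$. Then $\psi(x_1)z_1=\psi(x_2)z_2$. This point lies in an affine open subset of $Z$ defined over $L$, and its coordinates lie in $F_1\cap F_2=L$.
\end{proof}

Thm.~\ref{thm1} follows from Thm.~\ref{thm2} and Prop.~\ref{patch}.

\begin{proof}[Proof of Coro.~$\ref{coro}$]
Let $Z$ be the given variety and $\mathcal X$ a regular projective model. For a closed point $P$, the ring $R=\OO^h_{\mathcal X,P}$ satisfies (P), and every element of $\Omega_R$ restricts to one of the given valuations of $F$. By Thm.~\ref{thm1}, $Z$ has a point over the fraction field of $\wh\OO_{\mathcal X,P}$. As in the preceding proof, it also has a point over the fraction field of the ring of formal functions along a small open subset of each component of the closed fiber. By the patching theorem of Gille and Parimala \cite[Thm.~4.4]{GP}, which holds in every characteristic, these two conditions imply $Z(F)\ne\emptyset$.
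\end{proof}

\begin{remark}
One would expect Thm.~\ref{thm1} to hold with neither (P) nor (T). We have not proved this: the present argument does not cover wildly ramified groups over imperfect residue fields. Prop.~\ref{patch} and Sections 2--4 impose no condition on $k$. The essential missing step is an analogue of Lemma~\ref{conj}, whose proof relies on classical ramification theory.
\end{remark}

\end{document}
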